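\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\D}{\mathscr D}
\newcommand{\calL}{\mathscr L}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\sv}{\mathsf s}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Spectral multipliers in UMD spaces]{Conical square functions under Gaussian bounds and applications to spectral multipliers in UMD Banach spaces}
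\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a non-negative self-adjoint operator with Gaussian heat kernel upper bounds on a doubling space of dimension $D$. We prove that H\"ormander's spectral multiplier theorem for $L$ holds on $L^p(X)$, with the classical smoothness $s>D/2$, for every UMD space $X$ and $1<p<\infty$. Less smoothness suffices when the type and cotype of $L^p(X)$ are close to $2$. No lattice structure on $X$ is needed, and no positivity, contractivity or continuity of the heat kernel. The proof rests on a conical square function estimate, which is derived from a new martingale inequality for cocycles of Hilbert--Schmidt operators. It also extends the Duong--Robinson theorem for Gaussian bounds, and H\"ormander's Fourier multiplier theorem in its original form, to all UMD spaces.
\end{abstract}

\maketitle

\section{Introduction}

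H\"ormander's multiplier theorem \cite{Ho} is the model for a large family of estimates
\begin{equation}\label{eq:intro}
 \|\varphi(L)\|_{\calL(L^p)}\lesssim|\varphi(0)|+\sup_{t>0}\|\chi\,\varphi(t\,\cdot)\|_{C^s},\qquad 1<p<\infty,
\end{equation}
in which $L$ is a non-negative self-adjoint operator and $0\ne\chi\in C_c^\infty(0,\infty)$. Duong, Ouhabaz and Sikora \cite{DOS} proved \eqref{eq:intro} for $s>D/2$ on doubling spaces of dimension $D$, assuming only a Gaussian upper bound for the kernel of $e^{-tL}$. Without self-adjointness, the same bound allows one to extrapolate an $H^\infty$-calculus from $L^2$ to $L^p$ \cite{DR,DM}. These arguments start from boundedness on $L^2$, and give no information on $L^p(X)$ when $X$ is not a Hilbert space.

For the Laplacian, \eqref{eq:intro} can hold on $L^p(X)$ only if $X$ is a UMD space \cite{GD}. The problem considered here is whether UMD is sufficient for every operator with Gaussian bounds. The closest result is due to Deleaval, Kemppainen and Kriegler \cite{DKK}. It concerns UMD \emph{lattices}, and requires more than $\alpha D+\frac12$ derivatives in $L^2$, where $\alpha\in(0,1)$ depends on $p$ and on the convexity and concavity of $X$. Its proof uses the lattice maximal function and leaves general UMD spaces open. For these, transference gives an $H^\infty$-calculus when the semigroup is positive and contractive \cite{HP}, and Calder\'on--Zygmund theory applies when the kernels are H\"older continuous \cite{Fi}. A Gaussian upper bound implies neither property.

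We solve the problem affirmatively. If $X$ is any UMD space, with type $q_0\le\min(p,2)$ and cotype $q_1\ge\max(p,2)$, then \eqref{eq:intro} holds on $L^p(X)$ as soon as
\begin{equation}\label{eq:exponent}
 s>D\min\Big\{\frac12,\ \frac1{q_0}-\frac1{q_1}\Big\}.
\end{equation}
This is Theorem \ref{thm:hormander}. We treat pointwise Gaussian bounds only; the generalised Gaussian estimates also considered in \cite{DKK} are not covered.

Our starting point is the work of Hyt\"onen, van Neerven and Portal \cite{HNP}, continued on metric spaces by Kemppainen \cite{Ke}. They measure conical square functions by Gaussian norms. Covariance domination then turns local $L^2$ estimates into $X$-valued ones, and the $R$-boundedness of averaging operators controls the change of aperture. This yields a functional calculus on a Hardy space, which they identify with $L^p(X)$ in the case of the Laplacian by a $T(1)$ theorem. That last step needs smooth kernels, and we replace smoothness by compactness. The heat semigroup carries the local data at one scale to the next by a Hilbert--Schmidt operator, so that only boundedly many directions survive over many scales. Stopping times remove these directions one at a time.

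Section \ref{sec:prelim} contains a martingale form of the averaging estimate of \cite{HNP}, and Section \ref{sec:main} the induction just described. Tent spaces, and operators acting on them, are treated in Sections \ref{sec:tent} and \ref{sec:od}. We prove the conical square function estimate in Section \ref{sec:square}, deduce the multiplier theorems in Section \ref{sec:calculus}, and turn to differential operators in Section \ref{sec:diff}. Several further ideas are borrowed. The main estimate extends Gordin's martingale approximation \cite{Go}. Its proof uses a matrix version of the adapted martingales of \cite{CJS}, and exterior powers as in the ergodic theory of compact cocycles \cite{Ru}. Our use of decoupling follows \cite{HyTb}.

We close with two other consequences. First, under Gaussian bounds an $H^\infty$-calculus on $L^2$ passes to $L^p(X)$ for every UMD space $X$, with no loss of angle (Theorem \ref{thm:Hinfty}). Second, H\"ormander's condition of order $s>n/2$ suffices for scalar Fourier multipliers on $L^p(\R^n;X)$ (Theorem \ref{thm:fourier}). The earlier orders depended on the Fourier type of $X$ \cite{GW}, or on its type and cotype \cite{HyM}; the question whether the classical order always suffices was raised in \cite{HyM}.

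\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a complex UMD space and $1<p<\infty$. We fix $1<q_0\le\min(p,2)$ and $\max(p,2)\le q_1<\infty$ such that $X$ has type $q_0$ and cotype $q_1$. Our reference for Banach space theory is \cite{HNVW}. We write $T$ for $T\otimes I_X$. Since we work in algebraic tensor products, each function takes its values in a finite-dimensional subspace of $X$.

Let $H$ be a Hilbert space. For $\phi=\sum h_i\otimes\xi_i\in H\otimes X$, with $h_i$ orthonormal, put $\|\phi\|_\gamma^2=\E\|\sum\gamma_i\xi_i\|^2$, where the $\gamma_i$ are independent standard complex Gaussians. The completion $\gamma(H,X)$ is a subspace of $L^2(X)$. It is therefore UMD, of type $q_0$ and cotype $q_1$, uniformly in $H$. We use the notation
\[
 |\phi|:=\|\langle\phi,\xi^*\rangle\|_H,\qquad\xi^*\in X^*,
\]
and an inequality between such quantities is meant to hold for every $\xi^*$. Sequences are regarded as elements of $\ell^2(H)\otimes X$. The next lemma is \emph{covariance domination} \cite[Proposition 2.1]{HNP}, combined with the triangle inequality; the Hilbert spaces involved may differ.

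\begin{lemma}\label{lem:CD}
If $|\phi|^2\le\sum_i|\psi_i|^2$, then $\|\phi\|_\gamma\le\sum_i\|\psi_i\|_\gamma$.
\end{lemma}

For a finite sequence $\phi=(\phi_k)$ of $H\otimes X$-valued functions we set
\[
 \tn{\phi}:=\|\phi\|_{L^p(Y)},\qquad Y=\gamma(\ell^2(H),X).
\]
This norm is invariant under changes of sign of the $\phi_k$. Hence $\tn{(T_k\phi_k)}\lesssim\tn\phi$ whenever the scalar operators $T_k$ are $R$-bounded on $L^p(Y)$.

Let $(\F_k)$ be a filtration generated by countable partitions into sets of finite positive measure, with conditional expectations $\E_k$. Let $\e_k$ be independent random signs. We need four known facts, valid in any UMD space $Y$.
\begin{enumerate}
\item[(F1)] The $\E_k$ are $R$-bounded on $L^p(Y)$ \cite{Bo}.
\item[(F2)] Martingale differences satisfy $\|\sum d_k\|_p\eqsim\E\|\sum\gamma_kd_k\|_p$. In particular, $\|\sum d_k\|_p\eqsim_r\tn d$ if the $d_k$ take values in $\C^r\otimes X$.
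\item[(F3)] (Decoupling; see \cite[Section 4.4]{HNVW} or \cite{HyTb}.) If $g_k$ is $\F_{k+1}$-measurable, then
\[
 \int\E\Big\|\sum\e_kg_k(x)\Big\|^p\ud\mu(x)\eqsim\int\E\Big\|\sum\e_kg_k(x_k)\Big\|^p\ud\mu(x).
\]
Here, given $x$, the points $x_k$ are independent, and the law of $x_k$ is the normalised measure on the atom of $\F_k$ containing $x$.
\item[(F4)] If $Y$ has cotype less than $q$, then for $y_\nu\in Y$ and scalar functions $\eta_\nu$ we have $\E\|\sum\e_\nu\eta_\nu y_\nu\|_{L^q(Y)}\lesssim\sup_\nu\|\eta_\nu\|_q\,\E\|\sum\e_\nu y_\nu\|$ \cite[Lemma 3.1]{HV}.
\end{enumerate}

They give the following version of the main estimate of \cite{HNP}.

\begin{lemma}\label{lem:av}
Let $Y=\gamma(\ell^2(H),X)$ and let $s\ge1$ be an integer. Let $(k,\eta)$ range over all pairs such that $\eta$ is $\F_{k+s}$-measurable and $\E_k|\eta|^q\le1$. The operators $f\mapsto\eta\E_kf$ have $R$-bound $\lesssim s$ on $L^p(Y)$ if $q>q_1$. The same holds for $f\mapsto\E_k(\eta f)$ if $q>q_0'$.
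\end{lemma}

\begin{proof}
Consider a finite sum $\sum_\nu\e_\nu\eta_\nu\E_{k_\nu}f_\nu$. Splitting it according to $k_\nu$ modulo $s$, we may assume that $s=1$. By (F3), we may replace $\eta_\nu(x)$ by $\eta_\nu(x_{k_\nu})$, leaving the vectors $\E_{k_\nu}f_\nu(x)$ unchanged. For fixed $x$ the new coefficients have $L^q$-norm at most $1$. As $q>q_1\ge p$, they are removed by (F4), and (F1) finishes the proof of the first claim. The second follows by duality, since $L^p(Y)$ is $K$-convex and $Y^*$ has cotype $q_0'\ge p'$.
\end{proof}

In particular, fix $q>\max(q_1,q_0')$. If $0\le\eta_k\le1$ is $\F_{k+s}$-measurable and $\E_k\eta_k\le\theta$ for all $k$, then
\begin{equation}\label{eq:small}
 \tn{(\eta_k\E_k\phi_k)}+\tn{(\E_k(\eta_k\phi_k))}\lesssim s\,\theta^{1/q}\tn\phi.
\end{equation}

\section{Main estimate}\label{sec:main}

In this section $\F_0\subseteq\dots\subseteq\F_N$ are finite $\sigma$-algebras in a probability space, and $H$ is a separable Hilbert space.

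\begin{assumption}\label{as:M}
For $0\le k\le n\le N$, $M_{n,k}$ and $B_n$ are $\F_n$-measurable random operators on $H$, and $b_k$ is a random element of $\calL(H,\C)$, not necessarily $\F_k$-measurable. They satisfy
\[
 M_{k,k}=I,\qquad M_{n,l}M_{l,k}=M_{n,k},\qquad b_nM_{n,k}=b_k.
\]
With $G_k:=\E_k(b_k^*b_k)$, there is a constant $K\ge1$ such that:
\begin{enumerate}
\item[\rm(M1)] $\|M_{n,k}\|$, $\|b_k\|$ and the Hilbert--Schmidt norm of $M_{k+1,k}$ are at most $K$;
\item[\rm(M2)] $\E_k\|M_{k+s,k}u\|^2\le K\langle G_ku,u\rangle+K2^{-s/K}\|u\|^2$ for $u\in H$ and $1\le s\le N-k$;
\item[\rm(M3)] $\E_k\sum_{n>k}\|B_nM_{n,k}\|^2\le K$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumption \ref{as:M}, let $(\phi_k)_{k=1}^N$ and $(f_k)_{k=1}^N$ be adapted sequences in $H\otimes X$, and put
\[
 \rho_k=\E_k\sum_{n>k}M_{n,k}^*(G_n\phi_n-B_n^*f_n),\qquad0\le k\le N.
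\]
Then, with a constant depending only on $K$, $p$ and $X$,
\[
 \Big\|\sum_kb_k\phi_k\Big\|_{L^p(X)}\lesssim\mathcal N:=\tn\phi+\tn f+\tn\rho.
\]
\end{theorem}

When $H=\C$, $M_{n,k}=b_k=1$ and $B_n=0$, this follows from (F2), because $\phi_k+\rho_k-\rho_{k-1}$ is a martingale difference. In general we group the terms into longer and longer blocks.

We may assume that $\dim H=\infty$, by adding a summand on which $b_k$, $B_k$ and $M_{n,k}$ $(n>k)$ vanish. We denote singular values by $\sv_1\ge\sv_2\ge\cdots$ and exterior powers by $\wedge^r$, so that $\|\wedge^rM\|=\sv_1(M)\cdots\sv_r(M)$.

A \emph{subdivision} is a sequence $\sigma$ of stopping times $0=\sigma_0\le\sigma_1\le\dots\le N$ that increases strictly until it reaches $N$. An upper index $i$ stands for evaluation at $\sigma_i$; thus $\E^i=\E(\,\cdot\,|\F_{\sigma_i})$, $G^i=G_{\sigma_i}$ and $M^{n,i}=M_{\sigma_n,\sigma_i}$. The block sums
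\[
 \Phi_i=\Phi_i(\sigma):=\sum_{\sigma_{i-1}<k\le\sigma_i}M_{\sigma_i,k}\phi_k
\]
are $\F^i$-measurable and satisfy $\sum_ib^i\Phi_i=\sum_kb_k\phi_k$.

\begin{definition}
Let $r\ge0$ and $\lambda_{n,i}:=1_{\{\sigma_n<N\}}\|\wedge^{r+1}M^{n,i}\|$. The subdivision $\sigma$ has \emph{rank $r$ with constant $C$} if, for all $i,s\ge0$,
\begin{enumerate}
\item[(R1)] $\E^i\lambda_{i+s,i}\le C2^{-s/C}$;
\item[(R2)] $\sum_{\sigma_i<k\le\sigma_{i+1}}\|B_kM_{k,\sigma_i}\|^2\le C$;
\item[(R3)] $\tn{\Phi(\sigma)}\le C\mathcal N$.
\end{enumerate}
\end{definition}

In the next two lemmas, constants depend only on $r,C,K,p,X$.

\begin{lemma}\label{lem:Psi}
If $\sigma$ has rank $r$, then $\Psi:=((1+s)\lambda_{i+s,i}\Phi_i)_{i\ge1,s\ge0}$ satisfies
\[
 \tn\Psi\lesssim\mathcal N,\qquad\sum_n\Big(\sum_{i\le n}\lambda_{n,i}|\Phi_i|\Big)^2\lesssim|\Psi|^2.
\]
\end{lemma}

\begin{proof}
Since $\lambda_{n,i}\le K^{r+1}$, we can apply \eqref{eq:small} to the filtration $(\F^i)$ for each $s\ge1$. The resulting bounds are summable by (R1) and (R3). The second estimate is the Cauchy--Schwarz inequality.
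\end{proof}

\begin{lemma}\label{lem:reduce}
If there is a subdivision $\sigma$ of rank $r\ge1$, then there is a subdivision $\tau$ of rank $r-1$.
\end{lemma}

\begin{proof}
An integer $h\ge1$ and numbers $\e,\Lambda>0$ will be fixed below. We define stopping times $0=\nu_0\le\nu_1\le\cdots$ of $(\F^i)$ and put $\tau_j=\sigma_{\nu_j}$. If $\tau_j=N$, let $\nu_{j+1}=\nu_j$. Otherwise choose an $\F_{\tau_j}$-measurable isometry $J:\C^r\to H$. It is arbitrary if $j<h$, and for $j\ge h$ we require that
\begin{equation}\label{eq:J}
 \|(I-JJ^*)M_{\tau_j,\tau_{j-h}}\|=\sv_{r+1}(M_{\tau_j,\tau_{j-h}}).
\end{equation}
For $k\ge\tau_j$ put
\[
 J_k=M_{k,\tau_j}J,\qquad\beta=b_{\tau_j}J,\qquad\Gamma_k=J_k^*G_kJ_k=\E_k(\beta^*\beta).
\]
Thus $(\Gamma_k)$ is a martingale of non-negative $r\times r$ matrices, bounded by $K^2$. Let $\nu_{j+1}$ be the first $i>\nu_j$ for which one of the following holds:
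\begin{enumerate}
\item[(a)] $\sigma_i=N$;
\item[(b)] $\Gamma^{\nu_j}$ or $\Gamma^i$ has an eigenvalue less than $\e$;
\item[(c)] $\sum_{\nu_j<l\le i}\|\Gamma^l-\Gamma^{l-1}\|^2+\sum_{\tau_j<k\le\sigma_i}\|B_kM_{k,\tau_j}\|^2>\Lambda$.
\end{enumerate}

\emph{Proof of \textup{(R1)}.} Let $j\ge h$ and $n=\tau_{j+h+1}$, and work on the event $\{n<N\}$. By \eqref{eq:J},
\[
 \|\wedge^rM_{n,\tau_{j-h}}\|\le K^{r-1}\sv_r(M_{n,\tau_{j-h}})\le K^r\big(\sv_r(J_n)+\sv_{r+1}(M_{\tau_j,\tau_{j-h}})\big).
\]
With $i=\nu_{j-h}$ we have $\nu_j\ge i+h$, so the last singular value is at most $K\lambda_{i+h,i}^{1/(r+1)}$.

To estimate $\sv_r(J_n)\le K$, note that (b) or (c) holds at $\nu_{j+1}$. Given $\F_{\tau_j}$, case (c) has probability at most $(rK^4+K)/\Lambda$, by the orthogonality of martingale differences and (M3). In case (b), let $\kappa$ be the first of the times $\tau_j,\tau_{j+1}$ at which $\Gamma$ has an eigenvalue less than $\e$, and let $a$ be a corresponding $\F_\kappa$-measurable unit eigenvector. Then $u=J_\kappa a$ satisfies $\|u\|\le K$ and $\langle G_\kappa u,u\rangle<\e$. Since $n\ge\kappa+h$,
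\[
 \sv_r(J_n)\le\|J_na\|\le K\|M_{\kappa+h,\kappa}u\|,
\]
and (M2) applies at the time $\kappa$. Altogether,
\[
 \E\big(1_{\{n<N\}}\|\wedge^rM_{n,\tau_{j-h}}\|\,\big|\,\F_{\tau_{j-h}}\big)
 \lesssim(C2^{-h/C})^{\frac1{r+1}}+\Lambda^{-1}+(\e+2^{-h/K})^{\frac12},
\]
with a constant depending only on $r$ and $K$. Fix $h,\Lambda,\e$ so that the left side is at most $\frac12$. Norms of exterior powers are submultiplicative, and here they are bounded by $K^r$. Iteration in steps of length $2h+1$ therefore gives (R1) for $\tau$, with $r-1$ in place of $r$.

\emph{Proof of \textup{(R2)}.} By (c), the terms with $k\le\sigma_{\nu_{j+1}-1}$ contribute at most $\Lambda$. By (R2) for $\sigma$, the others contribute at most $K^2C$.

\emph{Proof of \textup{(R3)}.} Consider a block with $\tau_j<N$, and write $\nu=\nu_j$, $\nu'=\nu_{j+1}$. If $\Gamma^\nu$ has an eigenvalue less than $\e$, then $\Phi_{j+1}(\tau)=\Phi_{\nu+1}$. Call the block \emph{regular} otherwise. In a regular block, $\Gamma^i\ge\e I$ and $\sigma_i<N$ for $\nu\le i<\nu'$. Define
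\[
 z^i=\sum_{\nu<l\le i}M^{i,l}\Phi_l,\qquad y^i=(J^i)^*(G^iz^i+\rho^i),\qquad u^i=\sum_{\sigma_{i-1}<k\le\sigma_i}J_k^*B_k^*f_k.
\]
We have to estimate $z^{\nu'}=\Phi_{j+1}(\tau)$. The definition of $\rho$ gives
\begin{equation}\label{eq:mart}
 y^i-\sum_{\nu<l\le i}u^l=\E^i\sum_{k>\tau_j}(\beta^*b_k\phi_k-J_k^*B_k^*f_k),\qquad i\ge\nu,
\end{equation}
which is a martingale. Moreover, (R2) for $\tau$ gives
\begin{equation}\label{eq:u}
 \Big(\sum_{\nu<i\le\nu'}|u^i|\Big)^2\lesssim\sum_{\tau_j<k\le\tau_{j+1}}|f_k|^2.
\end{equation}
For $\nu\le i<\nu'$ we decompose
\[
 z^i=J^ia^i+e^i,\qquad a^i:=(\Gamma^i)^{-1}y^i.
\]

We first bound $e^i$. Pairing with $\xi^*$, we may argue in $H$. Write $e^i=J^ic+e^\perp$, with $e^\perp$ orthogonal to the range $W$ of $J^i$. From $(J^i)^*G^ie^i=-(J^i)^*\rho^i$ we get $\Gamma^ic=-(J^i)^*(\rho^i+G^ie^\perp)$. Hence $|e^i|\lesssim|\rho^i|+\operatorname{dist}(z^i,W)$. Let $w^i$ be the exterior product of the $r$ columns of $J^i$. Since $\e I\le\Gamma^i\le K^2(J^i)^*J^i$, we have $\|w^i\|\eqsim1$. For $\nu<l\le i$ and $v\in H$ it follows that
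\[
 \operatorname{dist}(M^{i,l}v,W)=\frac{\|(\wedge^{r+1}M^{i,l})(v\wedge w^l)\|}{\|w^i\|}\lesssim\lambda_{i,l}\|v\|.
\]
Therefore
\begin{equation}\label{eq:e}
 |e^i|\lesssim|\rho^i|+\sum_{l\le i}\lambda_{i,l}|\Phi_l|,\qquad\nu\le i<\nu'.
\end{equation}

We turn to $a^i$. For $\nu<i\le\nu'$ put
\begin{equation}\label{eq:g}
 g^i:=y^i-\Gamma^ia^{i-1}=(J^i)^*\big(G^i(M^{i,i-1}e^{i-1}+\Phi_i)+\rho^i\big)
\end{equation}
and
\[
 d^i:=(\Gamma^{i-1})^{-1}(g^i-u^i)=(\Gamma^{i-1})^{-1}\big((y^i-y^{i-1}-u^i)-(\Gamma^i-\Gamma^{i-1})a^{i-1}\big).
\]
Set $d^i=0$ outside the regular blocks. The event that $\nu_j<i\le\nu_{j+1}$ and that this block is regular belongs to $\F^{i-1}$. By \eqref{eq:mart}, $(d^i)$ is thus a martingale difference sequence. So is $Z_j:=\sum_{\nu_j<i\le\nu_{j+1}}d^i$, and the two sequences have the same sum. By (F2),
\begin{equation}\label{eq:Z}
 \tn Z\lesssim\tn d.
\end{equation}
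For $\nu<i<\nu'$ we have
\[
 a^i-a^{i-1}=(\Gamma^i)^{-1}g^i=d^i+(\Gamma^{i-1})^{-1}u^i+\big((\Gamma^i)^{-1}-(\Gamma^{i-1})^{-1}\big)g^i,
\]
while $a^\nu=(\Gamma^\nu)^{-1}J^*\rho^\nu$. Condition (c) fails before $\nu'$, so summation and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:a}
 |a^{\nu'-1}|\lesssim|\rho^\nu|+|Z_j|+|d^{\nu'}|+\sum_{\nu<i<\nu'}|u^i|+\Big(\sum_{\nu<i<\nu'}|g^i|^2\Big)^{\frac12}.
\end{equation}

Finally we sum over the blocks. Let $\Sigma^2=|\Phi(\sigma)|^2+|\Psi|^2+|f|^2+|\rho|^2$. By \eqref{eq:u}--\eqref{eq:g} and Lemma \ref{lem:Psi}, $|e|^2+|g|^2+|d|^2\lesssim\Sigma^2$. Since $|z^{\nu'}|\lesssim|\Phi_{\nu'}|+|e^{\nu'-1}|+|a^{\nu'-1}|$, estimate \eqref{eq:a} gives $|\Phi(\tau)|^2\lesssim\Sigma^2+|Z|^2$. Covariance domination and \eqref{eq:Z} now show that $\tn Z\lesssim\tn d\lesssim\mathcal N$, and then that $\tn{\Phi(\tau)}\lesssim\mathcal N$.
\end{proof}

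\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $r\ge4K^2$. By (M1) and the inequality of arithmetic and geometric means,
\[
 \|\wedge^{r+1}M_{k+1,k}\|\le\big(K^2/(r+1)\big)^{(r+1)/2}\le\tfrac12.
\]
Also $\|B_{k+1}M_{k+1,k}\|$ is bounded if the $B_n$ are, and we first suppose that $\|B_n\|\le K$ for all $n$. Then $\sigma_i=\min(i,N)$ has rank $r$. Applying Lemma \ref{lem:reduce} $r$ times, we obtain a subdivision $\sigma$ of rank $0$. If $\zeta$ is the first index with $\sigma_\zeta=N$, then
\[
 \Big|\sum_kb_k\phi_k\Big|\le K|\Phi_\zeta|+K\sum_{i<\zeta}\lambda_{\zeta-1,i}|\Phi_i|\lesssim|\Phi|+|\Psi|,
\]
and Lemmas \ref{lem:CD} and \ref{lem:Psi} give the result.

Only this case is used below. To remove the bound on $B_n$, replace $B_n$ by $B_n'=B_n1_{\{\|B_nM_{n,n-1}\|\le K\}}$, for which the trivial subdivision again satisfies (R2). The argument above then bounds the left side by $\tn\phi+\tn f+\tn{\rho'}$, where $\rho'$ is formed with $B'$. Accordingly, we include in Assumption \ref{as:M}, and in the statement of the theorem, the normalisation
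\begin{equation}\tag{M4}
 \|B_n\|\le K\quad\text{for all }n,
\end{equation}
under which no such replacement is needed.
\end{proof}

\section{Dyadic tent spaces}\label{sec:tent}

From now on $(\Omega,d,\mu)$ is a metric space with a Borel measure. The volumes $V(x,r)=\mu(B(x,r))$ are positive and finite, and for some $D>0$,
\[
 V(x,ar)\lesssim a^DV(x,r),\qquad a\ge1.
\]
Fix $\delta=\frac1{100}$ and put $\ell_k=\delta^k$. By \cite[Theorem 4.1]{HK}, after a shift of indices, there are finitely many systems $\D^\iota=(\D_k^\iota)_{k\in\Z}$ of successively finer countable Borel partitions with two properties. Each $Q\in\D_k^\iota$ satisfies $B(x_Q,c_0\ell_k)\subseteq Q\subseteq B(x_Q,C_0\ell_k)$ for some $x_Q$. Each ball of radius $\ell_k$ lies in a member of some $\D_k^\iota$. Cubes are understood to carry their generation with them. We write $Q_k^\iota(x)$ for the cube of $\D_k^\iota$ containing $x$, and omit $\iota$ when it equals $1$.

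\begin{definition}
For a finitely non-zero sequence $F=(F_k)_{k\in\Z}$ in $L^2(\Omega)\otimes X$ and $n\ge0$, let $\|F\|_{\iota,n}$ be the norm $\tn{\cdot}$ of the sequence of functions
\[
 x\mapsto\mu(Q_{k-n}^\iota(x))^{-\frac12}1_{Q_{k-n}^\iota(x)}F_k\in L^2(\Omega)\otimes X.
\]
The \emph{tent space norm} is $\|F\|_{T^p(X)}:=\|F\|_{1,0}$.
\end{definition}

This is a discrete form of the norm introduced in \cite{HNP}, with $\delta^{-n}$ in the role of the aperture.

\begin{proposition}\label{prop:tent}
\begin{enumerate}
\item[\rm(1)] The norms $\|\cdot\|_{\iota,0}$ are equivalent.
\item[\rm(2)] For every $\e>0$,
\[
 \|F\|_{\iota,n}\lesssim\delta^{-nD(\frac1{q_0}-\frac12+\e)}\|F\|_{\iota,0},\qquad
 \|F\|_{\iota,0}\lesssim\delta^{-nD(\frac12-\frac1{q_1}+\e)}\|F\|_{\iota,n}.
\]
\item[\rm(3)] $\|F\|_{T^p(X)}\eqsim\sup\{|\sum_k\int\langle F_k,F_k'\rangle\ud\mu|:\|F'\|_{T^{p'}(X^*)}\le1\}$.
\end{enumerate}
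\end{proposition}

\begin{proof}
Let $y_{k,A}\in Y$ be the sequence whose only non-zero entry is $1_AF_k$, in place $k$. If for each $k$ the sets $A$ are disjoint, these vectors are $1$-unconditional.

(1) Let $A$ run through the non-empty sets $Q\cap Q'$ with $Q\in\D_k^\iota$ and $Q'\in\D_k^{\iota'}$. Then $\|F\|_{\iota,0}=\|\sum\e_{k,A}\mu(Q)^{-1/2}1_Qy_{k,A}\|_{L^p(Y)}$, and similarly for $\iota'$. Both cubes lie in a cube $Q''$ of comparable measure from one of the systems, and $1_{Q'}=\frac{\mu(Q'')}{\mu(Q)}1_{Q'}\fint_{Q''}1_Q$. Split the sum according to that system, and use (F1) and the contraction principle.

(2) For $Q\in\D_k^\iota$ with ancestor $P\in\D_{k-n}^\iota$, let $\eta=(\mu(P)/\mu(Q))^{1/2}1_Q$. Then
\[
 \E_{k-n}\big(\eta\,\mu(Q)^{-\frac12}1_Q\big)=\mu(P)^{-\frac12}1_P,\qquad
 \eta\,\E_{k-n}\big(\mu(P)^{-\frac12}1_P\big)=\mu(Q)^{-\frac12}1_Q,
\]
and $(\E_{k-n}\eta^q)^{1/q}\lesssim\delta^{-nD(1/2-1/q)}$ for $q\ge2$. Multiply by $y_{k,Q}$ and apply Lemma \ref{lem:av}, with $q$ close to $q_0'$ and to $q_1$ respectively.

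(3) By $K$-convexity, $L^p(Y)$ is normed by the corresponding space for $p'$ and $X^*$. In both spaces, the sequences occurring in the definition are the range of the projection $(g_k)\mapsto(x\mapsto1_{Q_k(x)}\E_kg_k(x))$. This projection is symmetric, and it is bounded by (F1) and Lemma \ref{lem:CD}.
\end{proof}

We also need the familiar fact that dyadic cubes have small boundaries. For $n>k$ let
\[
 \eta_{n,k}(x):=\exp\big(-d(Q_n(x),\Omega\setminus Q_k(x))/2\ell_n\big),
\]
which is read as $0$ if $Q_k(x)=\Omega$.

\begin{lemma}\label{lem:boundary}
There is $c>0$ such that $\E_k\eta_{k+s,k}\lesssim2^{-cs}$.
\end{lemma}

\begin{proof}
Fix $Q\in\D_k$, and call a subcube $R\in\D_n$ marginal if $d(R,\Omega\setminus Q)<\ell_n$. Subcubes of a non-marginal cube are non-marginal. Choose $s_1$ with $(2C_0+1)\delta^{s_1}\le c_0$. The cube of $\D_{n+s_1}$ containing $x_R$ is then non-marginal, and it carries a fixed fraction of $\mu(R)$. So the measure of the marginal cubes decays geometrically with the generation. Outside those of generation $k+\lfloor s/2\rfloor$ we have $\eta_{k+s,k}\le\exp(-\frac12\delta^{-s/2})$.
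\end{proof}

\section{Kernel estimates and operators on tent spaces}\label{sec:od}

A sequence $(W_k)$ of operators on $L^2(\Omega)$ acts by $F\mapsto(W_kF_k)$. We give two criteria for its boundedness on $T^p(X)$.

\begin{proposition}\label{prop:block}
Suppose that each $W_k$ is a contraction commuting with $1_P$ for all $P\in\D_{k-n}^\iota$. Then $(W_k)$ has norm $\lesssim\delta^{-nD\alpha}$ on $T^p(X)$, for every $\alpha>1/q_0-1/q_1$.
\end{proposition}

\begin{proof}
By covariance domination, $(W_k)$ is contractive for $\|\cdot\|_{\iota,n}$. Apply Proposition \ref{prop:tent}.
\end{proof}

For an operator $S$ with kernel $S(x,y)$, let $\|S\|_{\ell,\e}$ be the least constant that bounds, almost everywhere, the integrals of
\[
 |S(x,y)|(1+d(x,y)/\ell)^\e
\]
in each of the two variables. This norm is submultiplicative. A sequence $(T_k)$ is called \emph{local} if for every $a>0$,
\[
 |T_k(x,y)|\le C_aV(x,\ell_k)^{-1}e^{-ad(x,y)/\ell_k}.
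\]
By doubling, products and adjoints of local sequences are local. The next result replaces Bourgain's translation lemma \cite{Bo}. It holds for every $\e>0$, whatever the type and cotype of $X$.

\begin{proposition}\label{prop:schur}
If $(T_k)$ and $(T_k')$ are local and $\e>0$, then $(T_kS_kT_k')$ has norm $\lesssim\sup_k\|S_k\|_{\ell_k,\e}$ on $T^p(X)$.
\end{proposition}

\begin{proof}
Normalise the supremum to be $1$. Let $E_k(x,y)=V(x,\ell_k)^{-1}e^{-d(x,y)/\ell_k}$. Up to a constant, the kernel of $T_kS_kT_k'$ is dominated by the composition $\kappa_k=E_k|S_k|E_k$. We have $\|\kappa_k\|_{\ell_k,\e}\lesssim1$, and $\kappa_k$ varies by a bounded factor on each product of two cubes of generation $k$.

Assign to $(x,y)$ the least $n\ge1$, and then the least $\iota$, such that $Q_{k-n}^\iota(x)=Q_{k-n}^\iota(y)$. Then $1+d(x,y)/\ell_k\gtrsim\delta^{-n}$. Fix $(n,\iota)$, and let $W_k$ be the corresponding part of the kernel. It suffices to show that $(W_k)$ has norm $\lesssim n\delta^{n\e}$ for $\|\cdot\|_{\iota,0}$. The factor $n$ allows us to restrict $k$ to one residue class modulo $n$.

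For $Q,R\in\D_k^\iota$ put $\widehat F_R=\mu(R)^{-1/2}1_RF_k$ and $W_{Q,R}=(\mu(R)/\mu(Q))^{1/2}1_QW_k1_R$, so that $\widehat{WF}_Q=\sum_RW_{Q,R}\widehat F_R$. We have
\[
 \mu(Q)\|W_{Q,R}\|\le\mu(Q)\mu(R)\sup_{Q\times R}|W_k|\lesssim\delta^{n\e}\iint_{Q\times R}\kappa_k\,(1+d/\ell_k)^\e\ud\mu\ud\mu.
\]
Divide $W_k$ by a suitable multiple of $\delta^{n\e}$. The matrix $\mu(Q)\|W_{Q,R}\|$ then has row sums at most $\mu(Q)$ and column sums at most $\mu(R)$. It is block diagonal, with one finite block for each $P\in\D_{k-n}^\iota$. In each block, add the product of the row and column deficits divided by the total deficit, if this is non-zero. We obtain a larger matrix $\pi(Q,R)$ whose row and column sums are exactly $\mu(Q)$ and $\mu(R)$. The operators $U_{Q,R}=\mu(Q)W_{Q,R}/\pi(Q,R)$, with $0/0=0$, are contractions.

Given $x$, choose independent random pairs $(\mathbf Q_k,\mathbf R_k)$ of subcubes of $P=Q_{k-n}^\iota(x)$, with law $\pi/\mu(P)$. Both marginals are the normalised measure on $P$, and
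\[
 \widehat{WF}_{\mathbf Q_k}=\E\big(U_{\mathbf Q_k,\mathbf R_k}\widehat F_{\mathbf R_k}\,\big|\,(\mathbf Q_j)_j\big).
\]
Using (F3), Jensen's inequality, covariance domination and (F3) again, we obtain
\[
 \|WF\|_{\iota,0}^p\eqsim\int\E\|(\widehat{WF}_{\mathbf Q_k})_k\|_\gamma^p\ud\mu\le\int\E\|(\widehat F_{\mathbf R_k})_k\|_\gamma^p\ud\mu\eqsim\|F\|_{\iota,0}^p.\qedhere
\]
\end{proof}

\section{Conical square functions under Gaussian bounds}\label{sec:square}

Let $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$, and let $H_0^\infty(\Sigma_\theta)$ be the space of bounded holomorphic functions on $\Sigma_\theta$ with power decay at $0$ and $\infty$.

\begin{assumption}\label{as:L}
The set $O\subseteq\Omega$ is open, and $L$ is a densely defined sectorial operator of angle $\omega<\pi/2$ in $L^2(O)$, not necessarily injective. For $\theta>\omega$ and $\varphi\in H_0^\infty(\Sigma_\theta)$ we have $\|\varphi(L)\|_{\calL(L^2)}\lesssim_\theta\|\varphi\|_\infty$. For some $m\ge2$ and $c>0$,
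\begin{equation}\label{eq:gauss}
 |e^{-tL}(x,y)|\lesssim\frac1{V(x,t^{1/m})}\exp\Big(-c\Big(\frac{d(x,y)}{t^{1/m}}\Big)^{\frac m{m-1}}\Big),\qquad t>0.
\end{equation}
\end{assumption}

For a non-negative self-adjoint operator, the assumption reduces to \eqref{eq:gauss}. Bounded operators on $L^2(O)$ are extended by zero to $L^2(\Omega)$. The following lemma is standard (cf.\ \cite{DR}).

\begin{lemma}\label{lem:complex}
For $\theta<\pi/2-\omega$ and $z\in\Sigma_\theta$, the kernels of $e^{-zL}$ and $zLe^{-zL}$ satisfy \eqref{eq:gauss} with $t=|z|$ and a smaller $c$.
\end{lemma}

\begin{proof}
Let $\ell=t^{1/m}$, and let $f,g\in L^2$ have $L^1$-norm one and supports in $B(x,\ell)$ and $B(y,\ell)$. Consider $\langle e^{-zL}g,f\rangle$ for $t/4<|z|<4t$ in a slightly larger sector. Factoring out $e^{-\e tL}$ on both sides bounds it by a multiple of $(V(x,\ell)V(y,\ell))^{-1/2}$. For real $z$ there is an additional Gaussian factor. The two-constants theorem retains a fixed power of that factor for $|z|=t$, $z\in\Sigma_\theta$. Doubling and Cauchy's formula complete the proof.
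\end{proof}

Put $t_k=\ell_k^m$ and $P_k=e^{-t_kL}$.

\begin{theorem}\label{thm:synthesis}
Under Assumption \ref{as:L}, let $(T_k)$ be local, and suppose that $\Theta_k=P_kT_k$ satisfies $\sum_k\|\Theta_k^*g\|_2^2\lesssim\|g\|_2^2$ for $g\in L^2(\Omega)$. Then
\[
 \Big\|\sum_k\Theta_kF_k\Big\|_{L^p(\Omega;X)}\lesssim\|F\|_{T^p(X)}.
\]
\end{theorem}

\begin{proof}
No constant below depends on the range of $k$, so for simplicity of notation let $F_k=0$ unless $1\le k\le N$. We apply Theorem \ref{thm:main} on each cube of $\D_0$, with normalised measure and the dyadic filtration, and add the $p$-th powers.

For $Q\in\D_k$ let
\[
 H_Q=L^2\big(\Omega,\mu(Q)^{-1}e^{-2d(\cdot,x_Q)/\ell_k}\mu\big).
\]
It is identified with $H=L^2(\Omega)$ through multiplication by the square root of the weight. Throughout the proof, $R\in\D_n$ is a subcube of $Q\in\D_k$ with $n>k$. Any local sequence $(A_k)$ satisfies
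\begin{equation}\label{eq:local}
 \|A_k\|_{\calL(H_Q)}\lesssim1,\qquad|A_ku(x)|\lesssim e^{2d(x,x_Q)/\ell_k}\|u\|_{H_Q},\qquad\|A_k\|_{HS(H_Q,H_R)}\lesssim1.
\end{equation}
The first bound is Schur's test, and the second follows from the Cauchy--Schwarz inequality and doubling. The second implies the third, because
\[
 \mu(R)^{-1}\int e^{4d(x,x_Q)/\ell_k-2d(x,x_R)/\ell_n}\ud\mu(x)\lesssim1
\]
when $4\ell_n\le\ell_k$.

Let $F_k^\sharp(x)$ be $F_k$, viewed in $H_{Q_k(x)}\otimes X$. A decomposition into annuli gives
\[
 |F_k^\sharp(x)|^2\lesssim\sum_{j\ge0}\sum_\iota e^{-\delta^{1-j}}\delta^{-jD}\fint_{Q_{k-j}^\iota(x)}|F_k|^2\ud\mu.
\]
By Lemma \ref{lem:CD} and Proposition \ref{prop:tent}, $\tn{F^\sharp}\lesssim\|F\|_{T^p(X)}$.

For $x\in Q$ define $b_k(x)u=P_ku(x)$, $u\in H_Q$. On $R$ define
\begin{align*}
 M_{n,k}&=e^{-(t_k-t_n)L}:H_Q\to H_R,&\phi_n&=T_nF_n\in H_R\otimes X,\\
 B_n&=\mu(R)^{-\frac12}1_R\Theta_n^*P_n:H_R\to H,&f_n&=\mu(R)^{-\frac12}1_RF_n\in H\otimes X.
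\end{align*}
The algebraic relations in Assumption \ref{as:M} are the semigroup law. Since $t_k/2\le t_k-t_n\le t_k$, conditions (M1) and (M4) follow from \eqref{eq:local}. Moreover $b_n\phi_n=\Theta_nF_n$ and $\tn\phi+\tn f\lesssim\tn{F^\sharp}$. It remains to check (M2) and (M3), and to estimate $\rho$. For $u\in H_Q$ we write $v=P_ku$. By \eqref{eq:local},
\begin{equation}\label{eq:v}
 |v(y)|^2\lesssim e^{d(x,y)/\ell_n}\|u\|^2,\qquad x\in Q,\ y\in\Omega.
\end{equation}

\emph{Proof of \textup{(M2)}.} Let $n=k+s$. By Lemma \ref{lem:complex}, $\delta^{-ms}(e^{-(t_k-t_n)L}-P_k)$ is local, uniformly in $s$. Hence $\|M_{n,k}u-v\|_{H_R}\lesssim\delta^{ms}\|u\|$. The average of $\|v\|_{H_R}^2$ over $R\subseteq Q$ is at most a multiple of
\[
 \fint_Q\int_\Omega V(x,\ell_n)^{-1}e^{-2d(x,y)/\ell_n}|v(y)|^2\ud\mu(y)\ud\mu(x).
\]
The part $y\in Q$ is $\lesssim\fint_Q|v|^2=\langle G_ku,u\rangle$. By \eqref{eq:v}, the part $y\notin Q$ is $\lesssim\|u\|^2\E_k\eta_{n,k}$, and Lemma \ref{lem:boundary} applies.

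\emph{Proof of \textup{(M3)}.} Let $(u_i)$ be an orthonormal basis of $H_Q$ and $\mathbf v=(P_ku_i)_i$. The second bound in \eqref{eq:local} says that $\|\mathbf v(y)\|_{\ell^2}\lesssim e^{2d(y,x_Q)/\ell_k}$. On $Q$ we have
\[
 \E_k\sum_{n>k}\|B_nM_{n,k}\|_{HS}^2=\sum_{n>k}\fint_Q\|\Theta_n^*\mathbf v\|_{\ell^2}^2\ud\mu.
\]
Let $Q^*=\{y:d(y,Q)<\ell_k\}$. By the $L^2$ hypothesis, $1_{Q^*}\mathbf v$ contributes $\lesssim\mu(Q^*)/\mu(Q)\lesssim1$. By locality, $\|\Theta_n^*(1_{\Omega\setminus Q^*}\mathbf v)\|_{\ell^2}\lesssim e^{-\ell_k/\ell_n}$ on $Q$, which is square summable in $n>k$.

\emph{Estimate of $\rho$.} On $Q$,
\begin{align*}
 \langle\rho_k,u\rangle&=\sum_{n>k}\fint_Q\big(\overline v\,\Theta_nF_n-\overline{\Theta_n^*v}\,F_n\big)\ud\mu\\
 &=\sum_{n>k}\fint_Q\int_\Omega\big[\overline{v(x)}\Theta_n(x,y)F_n(y)-\overline{v(y)}\Theta_n(y,x)F_n(x)\big]\ud\mu(y)\ud\mu(x).
\end{align*}
The integrand is antisymmetric, so the part $y\in Q$ vanishes. Thus $\rho_k=\sum_{n>k}\E_k\rho_{n,k}$, where the value of $\rho_{n,k}$ on $R$ is the element of $H_Q\otimes X$ obtained by applying $\fint_R\int_{\Omega\setminus Q}$ to this integrand. For $x\in R$, locality and \eqref{eq:v} give
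\begin{align*}
 \int_{\Omega\setminus Q}|\Theta_n(x,y)||F_n(y)|\ud\mu(y)&\lesssim\eta_{n,k}|F_n^\sharp|,\\
 \int_{\Omega\setminus Q}|\Theta_n(y,x)||v(y)|\ud\mu(y)&\lesssim\eta_{n,k}\|u\|.
\end{align*}
As $|v|\lesssim\|u\|$ on $Q$ and $\fint_R|F_n|\lesssim|F_n^\sharp|$, we conclude that $|\rho_{n,k}|\lesssim\eta_{n,k}|F_n^\sharp|$. For each $s$, apply covariance domination to $(\rho_{k+s,k}/\eta_{k+s,k})_k$, and then \eqref{eq:small} and Lemma \ref{lem:boundary}. This gives
\[
 \tn\rho\lesssim\sum_{s\ge1}s2^{-cs/q}\tn{F^\sharp}\lesssim\|F\|_{T^p(X)}.\qedhere
\]
\end{proof}

We can now state the conical square function estimate.

\begin{corollary}\label{cor:square}
Let $\psi_0(z)=ze^{-2z}$ and $f\in(L^2\cap L^p)\otimes X$. Uniformly for $1\le a\le\delta^{-m}$ and for finite ranges of $k$,
\[
 \Big\|\sum_k\psi_0(at_kL)F_k\Big\|_{L^p(X)}\lesssim\|F\|_{T^p(X)},\qquad\|(\psi_0(at_kL)f)_k\|_{T^p(X)}\lesssim\|f\|_{L^p(X)}.
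\]
\end{corollary}

\begin{proof}
The sequence $T_k=at_kLe^{-(2a-1)t_kL}$ is local. The finite sums $\sum\pm\psi_0(at_kz)$ are uniformly bounded on $\Sigma_\theta$ for $\theta<\pi/2$, so the $L^2$ hypothesis of Theorem \ref{thm:synthesis} follows by averaging over the signs. This proves the first estimate. The transpose of $L$ also satisfies Assumption \ref{as:L}. The first estimate for the transpose, on $L^{p'}(X^*)$, implies the second by Proposition \ref{prop:tent}(3).
\end{proof}

\section{Spectral multipliers and functional calculus}\label{sec:calculus}

We keep Assumption \ref{as:L} and put $\psi(z)=ze^{-3z}$.

\begin{proposition}\label{prop:criterion}
Let $(S_t)_{t>0}$ be a bounded, strongly measurable family of operators on $L^2(O)$ such that
\[
 T=\int_0^\infty\psi(tL)S_t\psi(tL)\frac{\ud t}t
\]
converges strongly as an improper integral. Suppose that $(e^{-at_kL}S_{at_k}e^{-at_kL})_k$ has norm at most $A$ on $T^p(X)$ for $1\le a\le\delta^{-m}$. Then $\|T\|_{\calL(L^p(X))}\lesssim A$. For every $\e>0$, one can take $A\lesssim\sup_t\|S_t\|_{t^{1/m},\e}$.
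\end{proposition}

\begin{proof}
The integral truncated at two of the points $t_k$ equals
\[
 \int_1^{\delta^{-m}}\sum_k\psi_0(at_kL)\big[e^{-at_kL}S_{at_k}e^{-at_kL}\big]\psi_0(at_kL)\frac{\ud a}a,
\]
with a finite sum. By Corollary \ref{cor:square}, its norm on $L^p(X)$ is $\lesssim A$. Pass to the limit by Fatou's lemma. The last assertion is Proposition \ref{prop:schur}.
\end{proof}

Fix a non-negative $\chi\in C_c^\infty(\frac13,\frac23)$ with $\int_0^\infty\psi^2\chi\,\frac{\ud t}t=1$, and set
\[
 \|\varphi\|_{s,q}=|\varphi(0)|+\sup_{t>0}\|\chi\,\varphi(t\,\cdot)\|_{W^{s,q}(\R)},
\]
where $W^{s,\infty}$ stands for $C^s$. Following \cite{DOS}, a non-negative self-adjoint $L$ satisfies the \emph{Plancherel condition} with exponent $q\in[2,\infty]$ if
\[
 \int|g(\ell L^{1/m})(x,y)|^2\ud\mu(x)\lesssim V(y,\ell)^{-1}\|g\|_q^2
\]
for all $\ell>0$ and all bounded Borel functions $g$ supported in $[0,1]$. Under \eqref{eq:gauss} this always holds for $q=\infty$, with the supremum norm \cite[Lemma 2.2]{DOS}. By \cite[Lemma 4.3]{DOS} (see also \cite[Lemma 4.1]{DSY}), it implies that
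\[
 \int|g(\ell^mL)(x,y)|^2(1+d(x,y)/\ell)^{2\sigma}\ud\mu(x)\lesssim V(y,\ell)^{-1}\|g\|_{W^{s,q}}^2
\]
for $s>\sigma>0$ and $g$ supported in $[\frac14,1]$. Applying the Cauchy--Schwarz inequality, for $g$ and for $\overline g$, we obtain
\begin{equation}\label{eq:DOS}
 \|g(tL)\|_{t^{1/m},\e}\lesssim\|g\|_{W^{s,q}},\qquad0<\e<s-D/2.
\end{equation}

\begin{theorem}\label{thm:hormander}
Let $L$ be a non-negative self-adjoint operator in $L^2(O)$ satisfying \eqref{eq:gauss}. Let $1<p<\infty$, and let $X$ be a UMD space of type $q_0\le\min(p,2)$ and cotype $q_1\ge\max(p,2)$. Then
\[
 \|\varphi(L)\otimes I_X\|_{\calL(L^p(O;X))}\lesssim\|\varphi\|_{s,q}
\]
for all bounded $\varphi:[0,\infty)\to\C$ that are continuous on $(0,\infty)$, in each of the following cases:
\begin{enumerate}
\item[$(a)$] $s>D/2$ and $q=\infty$;
\item[$(b)$] $s>D/2$, and $L$ satisfies the Plancherel condition with exponent $q$;
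\item[$(c)$] $s>D(1/q_0-1/q_1)$ and $q=\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Subtracting a constant and normalising, we assume that $\varphi(0)=0$ and $\|\varphi\|_{s,q}=1$. Let $g_t=\chi\,\varphi(\cdot/t)$ and $S_t=g_t(tL)$. By the spectral theorem, the operator $T$ of Proposition \ref{prop:criterion} is $\varphi(L)$. Cases $(a)$ and $(b)$ now follow from \eqref{eq:DOS}.

In case $(c)$, choose $\alpha>1/q_0-1/q_1$ and $0<\beta<1$ with $\beta s>D\alpha$. A Littlewood--Paley decomposition with ratio $\delta^{-\beta}$, multiplied by a cut-off, gives $g_t=\sum_{n\ge0}g_{t,n}$, where $g_{t,n}$ is supported in $[\frac14,1]$ and
\[
 \|g_{t,n}\|_\infty\lesssim\delta^{n\beta s},\qquad\|g_{t,n}\|_{C^N}\lesssim_N\delta^{-n\beta N}.
\]
Fix $a$ and $n$, and write $t=at_k$. For each $k$, partition $\Omega$ into Borel sets $E_\iota$ such that $B(y,\ell_{k-n})\subseteq Q_{k-n}^\iota(y)$ for $y\in E_\iota$. Define $R_{k,n}$ by
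\[
 g_{t,n}(tL)=\sum_\iota\sum_{P\in\D_{k-n}^\iota}1_P\,g_{t,n}(tL)\,1_{P\cap E_\iota}+R_{k,n}.
\]
By Proposition \ref{prop:block}, the first term, as a sequence in $k$, has norm $\lesssim\delta^{n(\beta s-D\alpha)}$ on $T^p(X)$. The sequence $(e^{-at_kL})$ is also bounded there, by Proposition \ref{prop:schur}, since it is a product of three local sequences. The kernel of $R_{k,n}$ is dominated by that of $g_{t,n}(tL)$ and vanishes for $d(x,y)<\ell_{k-n}$. By \eqref{eq:DOS} with $\e=N-D$,
\[
 \|R_{k,n}\|_{\ell_k,1}\lesssim\delta^{n(N-D-1)}\delta^{-n\beta N}\le\delta^n
\]
once $N$ is large, so Proposition \ref{prop:schur} applies to the remainder. Both bounds are summable in $n$, and Proposition \ref{prop:criterion} completes the proof.
\end{proof}

\begin{theorem}\label{thm:Hinfty}
Let $L$ satisfy Assumption \ref{as:L}, let $X$ be a UMD space, and let $1<p<\infty$. For $\omega<\theta<\pi/2$,
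\[
 \|\varphi(L)\otimes I_X\|_{\calL(L^p(O;X))}\lesssim\|\varphi\|_\infty,\qquad\varphi\in H_0^\infty(\Sigma_\theta).
\]
\end{theorem}

\begin{proof}
Take $S_t=c\,\varphi(L)\psi(tL)$ with $c^{-1}=\int_0^\infty\psi^3\frac{\ud t}t$, so that $T=\varphi(L)$. Let $\omega<\theta'<\theta$ and $\pi/2-\theta'<\beta<\pi/2-\omega$. For $\arg\lambda=\pm\theta'$ we have $(L-\lambda)^{-1}=\int e^{\lambda z}e^{-zL}\ud z$ along the ray $\arg z=\pm\beta$. By Lemma \ref{lem:complex},
\[
 \|(L-\lambda)^{-1}\|_{t^{1/m},1}\lesssim\int_0^\infty e^{-c'|\lambda|r}\big(1+(r/t)^{\frac1m}\big)\ud r\lesssim|\lambda|^{-1}\big(1+|t\lambda|^{-\frac1m}\big).
\]
Inserting this in the Cauchy integral for $S_t$ gives $\|S_t\|_{t^{1/m},1}\lesssim\|\varphi\|_\infty$. Apply Proposition \ref{prop:criterion}.
\end{proof}

\section{Multipliers associated with differential operators}\label{sec:diff}

Theorem \ref{thm:hormander} applies to the Dirichlet Laplacian on any open subset of $\R^n$, and to Schr\"odinger operators with non-negative locally integrable potentials. For sub-Laplacians on stratified groups the Plancherel condition holds with $q=2$ \cite{Ch}, so case $(b)$ extends the multiplier theorem of \cite{Ch} to all UMD spaces. Semigroups that need not be positive arise from homogeneous self-adjoint uniformly elliptic operators of order $m>n$ with bounded measurable coefficients \cite{Da}. When $X$ is the Schatten class $S^p$, the theorem says that $\varphi(L)$ is completely bounded on $L^p$ as soon as $\|\varphi\|_{s,\infty}<\infty$ for some $s>D|1/p-1/2|$.

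Proposition \ref{prop:criterion} does not require $S_t$ to be a function of $L$. For the Laplacian it therefore covers non-radial symbols as well.

\begin{theorem}\label{thm:fourier}
Let $X$ be a UMD space, $1<p<\infty$ and $s>n/2$. Every $\varphi\in L^\infty(\R^n)$ with
\[
 \sup_{t>0}\big\|\chi(|\cdot|^2)\varphi(t\,\cdot)\big\|_{W^{s,2}(\R^n)}<\infty
\]
is a Fourier multiplier on $L^p(\R^n;X)$.
\end{theorem}

\begin{proof}
Take $L=-\Delta$, and let $S_t$ have the symbol $\chi(t|\xi|^2)\varphi(\xi)$. Then $T$ has the symbol $\varphi$. By scaling, the Cauchy--Schwarz inequality and Plancherel's theorem, $\sup_t\|S_t\|_{\sqrt t,\e}<\infty$ for $0<\e<s-n/2$. Apply Proposition \ref{prop:criterion}.
\end{proof}

\begin{remark}
The UMD assumption in Theorems \ref{thm:hormander}, \ref{thm:Hinfty} and \ref{thm:fourier} is necessary, by \cite{GD}. On $L^p(\R^n)$ the norm of $(-\Delta)^{iu}$ grows at least like $|u|^{n|1/p-1/2|}$ \cite{SW}, while $\|\lambda^{iu}\|_{s,\infty}\lesssim(1+|u|)^s$. Hence the threshold \eqref{eq:exponent} is optimal for $X=\C$ and every $p$, and no order below $D/2$ can serve for all $p$ and $X$.
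\end{remark}

\end{document}
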